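\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[square,numbers,sort&compress]{natbib}
\usepackage[breaklinks=true,colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheoremstyle{mythmstyle}{\topsep}{\topsep}{\itshape}{}{\scshape}{.}{3pt}{}
\theoremstyle{mythmstyle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Embedded Helly systems and the Chv\'atal rank of empty polyhedra}
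\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A rational polyhedron in $\R^n$ without integer points is reduced to the empty set by a number of rounds of Chv\'atal-Gomory cuts that depends only on $n$. The upper bound on this number, which goes back to Cook, Coullard and Tur\'an in 1987, is $n^{O(n)}$, while the known lower bounds are linear. We prove that $O(n^7\log^7 n)$ rounds always suffice. We do so by passing certificates along a chain of embedded Helly systems from $\Z^n$ to $\R^n$, in such a way that the costs of the links add instead of multiplying. We then turn to polyhedra that do contain integer points. The Chv\'atal rank is polynomial in $n$ and $W$ for polytopes in $[0,W]^n$, and polynomial in $n$ and $\Delta$ for systems whose subdeterminants are at most $\Delta$.
\end{abstract}

\section{Depth of certificates in integer optimization}

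Let $Q$ be a closed convex subset of $\R^n$, and write $h_Q(a)=\sup\{\ip{a}{x}:x\in Q\}$. If $a\in\Z^n$ and $h_Q(a)$ is finite, then all integer points of $Q$ satisfy the {\em Chv\'atal-Gomory cut} $\ip{a}{x}\le\lfloor h_Q(a)\rfloor$. The {\em closure} $Q'$ consists of the points of $Q$ that satisfy all these cuts, and $\emptyset'=\emptyset$. We set $Q^{(0)}=Q$ and $Q^{(t+1)}=(Q^{(t)})'$, and call each application of the closure a {\em round}. The closure preserves inclusions and commutes with unimodular changes of coordinates.

If $P$ is a rational polyhedron, then so is every $P^{(t)}$, and for some $t$ it equals the integer hull $P_I=\conv(P\cap\Z^n)$~\cite{chvatal,schrijver80}. The least such $t$ is the {\em Chv\'atal rank} of $P$. When $P$ has no integer point we call it {\em empty}. Its rank is then the least {\em depth} of a cutting plane certificate of infeasibility, that is, the number of layers of cuts when each cut is derived from earlier layers. This paper is about the worst case of that depth.

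\begin{definition}
We denote by $\rho(n)$ the supremum of the Chv\'atal ranks of the empty rational polyhedra in $\R^n$.
\end{definition}

The {\em width} of a set $X$ along a vector $d$ is $\sup\{\ip{d}{x-x'}:x,x'\in X\}$. Let $w(n)$ be the least natural number\footnote{Here $\N$ denotes the positive integers, and logarithms are to base $2$.} such that, for $1\le r\le n$, every nonempty compact convex subset of $\R^r$ without integer points has width at most $w(n)$ along some nonzero vector of $\Z^r$. This is the {\em flatness constant}, rounded up. Kannan and Lov\'asz~\cite{KL} proved $w(n)=O(n^2)$, and Reis and Rothvoss~\cite{RR} proved
\begin{equation}\label{eq:flat}
w(n)=O(n\log^3 n).
\end{equation}

\begin{example}\label{ex:known} We recall the classical bounds on the rank.
\begin{enumerate}
\item Cook, Coullard and Tur\'an~\cite{CCT} proved that $\rho(n)$ is finite; see also~\cite[Theorem 23.3]{sch}. As in Lenstra's algorithm~\cite{lenstra}, one finds at most $w(n)+1$ parallel hyperplanes that contain all candidate integer points. A hyperplane can be handled by induction only after it has come to define a face, so the hyperplanes are removed one after another. This gives $\rho(n)\le (w(n)+1)(\rho(n-1)+1)+1$, and hence $\rho(n)\le n^{O(n)}$. Since $w(n)\ge n$, no flatness theorem can bring this recursion below $n!$.
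\item An empty polytope in $[0,1]^n$ has rank at most $n$~\cite{BEHS}, and rank $n$ occurs~\cite{CCH}. The upper bound uses the fact that every integer value of a coordinate defines a face of the cube. This is already false for $[0,2]^n$.
\item If $P$ has integer points, its rank is not bounded in terms of $n$ alone. For polytopes in $[0,1]^n$ it is polynomial in $n$~\cite{BEHS}; the maximum is $O(n^2\log n)$~\cite{ES} and $\Omega(n^2)$~\cite{RS}. If $P=\{x:Ax\le b\}$ and the integer matrix $A$ has subdeterminants at most $\Delta$ in absolute value, then the argument of Cook, Gerards, Schrijver and Tardos~\cite{CGST} bounds the rank by $n^{O(n)}\Delta^{n+1}$; see also~\cite[Theorem 23.4]{sch}.
\end{enumerate}
\end{example}

To our knowledge, $n^{O(n)}$ has remained the best upper bound on $\rho(n)$, and it has been open whether $\rho(n)$ is bounded by a polynomial. We prove that it is. Theorem~\ref{thm:main} gives
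\[
\rho(n)=O\big(n^5\,w(n)^2\log n\big)=O(n^7\log^7 n).
\]
As consequences, Theorem~\ref{thm:box} extends the polynomial bound for the unit cube to all boxes, and Theorem~\ref{thm:matrix} replaces the bound $n^{O(n)}\Delta^{n+1}$ by a polynomial in $n$ and $\Delta$.

Our terminology comes from the work of Basu, Chen, Conforti and Jiang~\cite{BCCJ} on the size of branch-and-cut certificates. They view $\Z^n$ as a Helly system embedded in larger ones, and transfer certificates between the systems. They also reduce the validity of a bound on an objective to the infeasibility of the reversed inequality. Our proof has analogous steps for depth, and applies them to all the mixed-integer systems between $\Z^n$ and $\R^n$ in turn.

\begin{remark} Size behaves very differently from depth. Some empty polytopes require $2^n/n$ cuts or branchings~\cite{CCH,DT}, and~\cite[Theorem 3.1]{BCCJ} derives such bounds from the Helly numbers of $\Z^n$ and $\R^n$. Our result says that the exponentially many cuts can always be arranged in polynomially many layers.

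For the split closure, a polynomial bound on the rank was recently obtained by Bhardwaj and Narayanan~\cite{BN}. Split cuts are stronger than Chv\'atal-Gomory cuts, so upper bounds for them do not carry over to $\rho(n)$.
\end{remark}

\section{Embedded Helly systems and transfer of lower bounds}

\begin{definition}\cite{hoffman,BCCJ}
A {\em Helly system} $[U,\cK]$ is a set $U$ together with a family $\cK$ of subsets that contains $\emptyset$ and $U$ and is closed under intersections. It is {\em embedded} in $[U',\cK']$ if $U\subseteq U'$ and the members of $\cK$ are the traces on $U$ of the members of $\cK'$.

For $U\subseteq\R^n$, we write $[U]$ for the system formed by the traces of convex sets. A convex set is {\em infeasible in $[U]$} if it is disjoint from $U$.
\end{definition}

For $d_1,\ldots,d_k\in\Z^n$, let
\[
U(d_1,\ldots,d_k)=\{x\in\R^n:\ip{d_j}{x}\in\Z\textrm{ for }j=1,\ldots,k\},
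\]
which is $\R^n$ when $k=0$. This set depends only on the lattice generated by $d_1,\ldots,d_k$. Every basis $d_1,\ldots,d_n$ of $\Z^n$ yields a chain of embedded systems
\begin{equation}\label{eq:chain}
[\Z^n]=[U(d_1,\ldots,d_n)]\subseteq[U(d_1,\ldots,d_{n-1})]\subseteq\cdots\subseteq[U(d_1)]\subseteq[\R^n].
\end{equation}

In a branch-and-cut tree, an inequality can be certified by refuting its reverse, at the price of two extra nodes~\cite[Theorem 4.1]{BCCJ}. For rounds of cuts this fails, as a well-known example shows (see~\cite[Section 23.3]{sch}).

\begin{example}\label{ex:triangle}
For $r\ge0$ with $2r\in\Z$, let $T_r=\conv\{(0,0),(0,1),(r,\frac12)\}$. If $r\ge\frac12$, then $T_r'\supseteq T_{r-1/2}$. To see this, let $a\in\Z^2$ and $p=(r-\frac12,\frac12)$. If $a_1\le0$, then $\ip{a}{p}\le\max\{0,a_2\}\le\lfloor h_{T_r}(a)\rfloor$. If $a_1\ge1$, then $\ip{a}{p}\le\ip{a}{(r,\frac12)}-\frac12\le\lfloor h_{T_r}(a)\rfloor$, because $\ip{a}{(r,\frac12)}$ is a multiple of $\frac12$.

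So the inequality $x_1\le0$, which is valid for the integer points, takes at least $2r$ rounds. Yet its reverse $T_r\cap\{x_1\ge1\}$ lies in the strip $0<x_2<1$ and vanishes in one round.
\end{example}

The obstacle in this example is that the reversed set is long. We now show that if it is narrow, its infeasibility in an embedded system can be transferred to a lower bound that holds in $[\R^n]$.

\begin{theorem}\label{thm:transfer}
Let $Q\subseteq\R^n$ be compact and convex, let $k\in\N$ and $d_1,\ldots,d_k\in\Z^n$, and let $\varphi(x)$ be an affine function of $\ip{d_1}{x},\ldots,\ip{d_k}{x}$. Let $\beta\in\R$, $\gamma>0$ and $W\in\N$, and put $C=\{x\in Q:\varphi(x)\le\beta\}$. Suppose that
\begin{enumerate}
\item $\varphi\ge\beta-\gamma$ on $Q$,
\item $C$ is infeasible in $[U(d_1,\ldots,d_k)]$, and
\item $C$ has width at most $W$ along each of $d_1,\ldots,d_k$.
\end{enumerate}
Then $\varphi>\beta-\gamma/2$ on $Q^{(t)}$, where $t=32k^2W^2$.
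\end{theorem}

\begin{proof}
Suppose that some $x^\star\in Q^{(t)}$ has $\varphi(x^\star)\le\beta-\gamma/2$. In particular, $x^\star\in C$. Write $y(x)=(\ip{d_1}{x},\ldots,\ip{d_k}{x})$ and $\varphi(x)=\varphi_0+\ip{c}{y(x)}$ with $c\in\R^k$. For $a\in\Z^k$ and $0\le s\le t$, let
\[
h_s(a)=\max\{\ip{a}{y(x)}:x\in Q^{(s)}\},\qquad H_s(a)=\lfloor h_s(a)\rfloor .
\]
The maximum exists because $Q^{(s)}$ is compact and contains $x^\star$. Both quantities are nonincreasing in $s$. Since $\sum_ja_jd_j$ is an integer vector,
\begin{equation}\label{eq:cut}
\ip{a}{y(x)}\le H_s(a)\qquad\textrm{for all }x\in Q^{(s+1)} .
\end{equation}
We will choose a box of directions $a$ on which $H_s(a)$ has little room to decrease, and then show that it decreases on half of the box every two rounds.

\smallskip
\noindent{\em Step 1: the box of directions.} Put
\[
G=2kW,\qquad E=kW(G+1)\le3k^2W^2,\qquad N=2(E+1)/\gamma .
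\]
Let $a^0\in\Z^k$ be the vector $-Nc$ rounded down in every coordinate, and let
\[
\A=a^0+\{1,\ldots,G\}^k,\qquad \A^+=a^0+\{0,\ldots,G+1\}^k .
\]
Every $a\in\A^+$ satisfies $\|a+Nc\|_\infty\le G+1$. By the third hypothesis,
\begin{equation}\label{eq:tilt}
\ip{a}{y(x)-y(x^\star)}\le -N\big(\varphi(x)-\varphi(x^\star)\big)+E\qquad\textrm{for all }a\in\A^+,\ x\in C .
\end{equation}
If $\varphi(x)=\beta$, the right hand side is at most $-N\gamma/2+E=-1$. For $x\in Q\setminus C$, the segment from $x^\star$ to $x$ contains a point of $C$ with $\varphi=\beta$, and therefore $\ip{a}{y(x)}<\ip{a}{y(x^\star)}$. Hence, for all $a\in\A^+$ and $s\le t$, every maximizer in the definition of $h_s(a)$ lies in $C$.

By the first hypothesis, the right hand side of~\eqref{eq:tilt} never exceeds $N\gamma/2+E=2E+1$. As $h_t(a)\ge\ip{a}{y(x^\star)}$, we obtain
\begin{equation}\label{eq:room}
H_0(a)-H_t(a)<h_0(a)-h_t(a)+1\le 2E+2\le8k^2W^2\qquad\textrm{for all }a\in\A .
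\end{equation}

\smallskip
\noindent{\em Step 2: at least half of the directions are regular.} Fix $s$ with $1\le s\le t-1$, and let $e_1,\ldots,e_k$ be the unit vectors of $\R^k$. For $a\in\A$, let
\[
D_j(a)=h_s(a+e_j)+h_s(a-e_j)-2h_s(a),
\]
which is nonnegative by convexity. Call $a$ {\em regular} (at time $s$) if $D_j(a)<1$ for all $j$.

Fix $j$, and consider points $p_g=p_0+ge_j$ of $\A^+$, $g=0,\ldots,G+1$, with $p_1,\ldots,p_G\in\A$. Let $x^+\in C$ attain $h_s(p_{G+1})$ and let $x^-\in C$ attain $h_s(p_0)$. Then
\[
\sum_{g=1}^GD_j(p_g)=\big(h_s(p_{G+1})-h_s(p_G)\big)-\big(h_s(p_1)-h_s(p_0)\big)\le\ip{d_j}{x^+}-\ip{d_j}{x^-}\le W .
\]
So at most $W$ of the points $p_1,\ldots,p_G$ have $D_j\ge1$. For each $j$, the box $\A$ is the union of $G^{k-1}$ such lines. Thus at most $kWG^{k-1}=|\A|/2$ directions fail to be regular.

\smallskip
\noindent{\em Step 3: if $a$ is regular at time $s$, then $H_{s+1}(a)\le H_{s-1}(a)-1$.} Otherwise $H_{s+1}(a)=H_{s-1}(a)=b$ for some $b\in\Z$. By~\eqref{eq:cut},
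\[
b\le h_{s+1}(a)\le h_s(a)\le H_{s-1}(a)=b .
\]
So $h_s(a)=b$, and there is $x\in Q^{(s+1)}\cap C$ with $\ip{a}{y(x)}=b$. Applying~\eqref{eq:cut} to $a-e_j$ and $a+e_j$ gives
\[
b-H_s(a-e_j)\le\ip{d_j}{x}\le H_s(a+e_j)-b .
\]
The two bounds are integers, and the upper one exceeds the lower one by at most $D_j(a)<1$. They are therefore equal, and $\ip{d_j}{x}\in\Z$. This holds for every $j$, so $x\in C\cap U(d_1,\ldots,d_k)$, contrary to the second hypothesis.

\smallskip
We now apply Steps 2 and 3 to the $16k^2W^2$ odd values $s=1,3,\ldots,t-1$. Adding up the decreases, we get $\sum_{a\in\A}(H_0(a)-H_t(a))\ge8k^2W^2|\A|$. This contradicts~\eqref{eq:room}.
\end{proof}

\begin{cor}\label{cor:transfer}
Under the hypotheses of Theorem~\ref{thm:transfer}, for every $i\in\N$ we have $\varphi>\beta-\gamma/2^i$ on $Q^{(32ik^2W^2)}$.
\end{cor}

\begin{proof}
The second and third hypotheses are inherited by subsets of $Q$. Apply the theorem $i$ times, halving $\gamma$ each time.
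\end{proof}

\begin{remark}
Step 2 is a form of the isolation lemma of Mulmuley, Vazirani and Vazirani~\cite{MVV}, in the version for bounded integer ranges due to Klivans and Spielman~\cite{KS}. Its role here is to remove the induction on the dimension. For most directions in the box, the optimal face is so small that a single round either deletes it or exhibits a point of the embedded system.
\end{remark}

\section{Flatness and a polynomial bound on the depth of infeasibility certificates}

An empty polytope is narrow along some integer vector, but it may be arbitrarily long along all vectors independent of that one. So Theorem~\ref{thm:transfer} cannot be applied to the whole polytope with $k=n$. Instead, we descend the chain~\eqref{eq:chain} while building an objective whose sublevel sets are narrow in more and more directions. Throughout this section, $w=w(n)$.

\begin{definition}\label{def:frame}
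Let $P\subseteq\R^n$ be a polytope and $0\le k\le n$. A {\em frame of order $k$} for $P$ consists of a basis $d_1,\ldots,d_n$ of $\Z^n$, with coordinates $y_j=\ip{d_j}{x}$, and affine functions $\psi_1,\ldots,\psi_k,\varphi$ such that the following hold.
\begin{enumerate}
\item Each $\psi_j-y_j$ is an affine function of $y_1,\ldots,y_{j-1}$, and $\varphi$ is an affine function of $y_1,\ldots,y_k$. (An affine function of no variables is a constant.)
\item On $P$ we have $\psi_1,\ldots,\psi_k\ge0$ and $\psi_1+\cdots+\psi_k\le\varphi$.
\end{enumerate}
We call $\varphi$ the {\em objective} of the frame and $[U(d_1,\ldots,d_k)]$ its {\em system}.
\end{definition}

Any basis together with $\varphi=0$ is a frame of order $0$. The first lemma says that the sublevel sets of the objective are narrow. Its proof is the size reduction step of lattice basis reduction~\cite{LLL}.

\begin{lemma}\label{lem:narrow}
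For every frame of order $k\ge1$ for $P$, the lattice generated by $d_1,\ldots,d_k$ has a basis $\tilde d_1,\ldots,\tilde d_k$ such that, for all $\beta\ge0$, the set $\{x\in P:\varphi(x)\le\beta\}$ has width at most $\beta$ along each $\tilde d_j$.
\end{lemma}

\begin{proof}
By induction on $i$, the coordinate $y_i$ is the sum of $\psi_i$, a linear combination of $\psi_1,\ldots,\psi_{i-1}$, and a constant. Starting from $y_j$, subtract integer multiples of $y_{j-1},\ldots,y_1$, in this order, to bring the coefficients of $\psi_{j-1},\ldots,\psi_1$ into $[0,1)$. This is possible because subtracting a multiple of $y_i$ does not change the coefficient of $\psi_l$ for $l>i$. The result is an integer vector $\tilde d_j$ with
\[
\ip{\tilde d_j}{x}=\kappa_j+\psi_j(x)+\sum_{i<j}\mu_{ji}\psi_i(x),\qquad \kappa_j\in\R,\quad 0\le\mu_{ji}<1 .
\]
The passage from $d_1,\ldots,d_k$ to $\tilde d_1,\ldots,\tilde d_k$ is integral and triangular with unit diagonal, so the lattice is unchanged. Finally, $\kappa_j\le\ip{\tilde d_j}{x}\le\kappa_j+\varphi(x)$ for all $x\in P$.
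\end{proof}

The second lemma extends a frame at any feasible point of its system. The value of the objective at that point grows only by an additive amount.

\begin{lemma}\label{lem:extend}
Let $P\subseteq\R^n$ be a polytope without integer points. Consider a frame of order $k<n$ for $P$ with objective $\varphi$, and a point $x^\star\in P\cap U(d_1,\ldots,d_k)$. Then $P$ has a frame of order $k+1$ whose objective $\varphi^+$ satisfies $\varphi^+(x^\star)\le\varphi(x^\star)+w$.
\end{lemma}

\begin{proof}
Write $u=(y_1,\ldots,y_k)$ and $v=(y_{k+1},\ldots,y_n)$, and let $u^\star\in\Z^k$ be the value of $u$ at $x^\star$. The slice $S$ of $P$ on which $u=u^\star$ is a nonempty polytope in the coordinates $v$, and it has no integer point. So it has width at most $w$ along a nonzero vector of $\Z^{n-k}$, which we may take to be primitive. A unimodular change of $d_{k+1},\ldots,d_n$ does not affect the conditions in Definition~\ref{def:frame}. After such a change, we may assume that
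\[
\max_Sy_{k+1}-\min_Sy_{k+1}\le w .
\]
Describe $P$ as $Bu+Mv\le b$. By linear programming duality for $S$, there is $\lambda\ge0$ with $\lambda^TMv=y_{k+1}$ for all $v$ and $\ip{\lambda}{b-Bu^\star}=\max_Sy_{k+1}$. The affine function $\ell^+(u)=\ip{\lambda}{b-Bu}$ then satisfies $y_{k+1}\le\ell^+(u)$ on all of $P$, and $\ell^+(u^\star)=\max_Sy_{k+1}$. In the same way, there is an affine function $\ell^-$ with $y_{k+1}\ge\ell^-(u)$ on $P$ and $\ell^-(u^\star)=\min_Sy_{k+1}$. Keep $\psi_1,\ldots,\psi_k$, and define
\[
\psi_{k+1}=y_{k+1}-\ell^-(u),\qquad \varphi^+=\varphi+\ell^+(u)-\ell^-(u).
\]
On $P$ we have $0\le\psi_{k+1}\le\ell^+(u)-\ell^-(u)$, so this is a frame of order $k+1$. At $x^\star$, the objective has increased by $\ell^+(u^\star)-\ell^-(u^\star)\le w$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $P\subseteq\R^n$ be a rational polyhedron or a compact convex set, and suppose that $P\cap\Z^n=\emptyset$. Then $P^{(t)}=\emptyset$ for
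\[
t=\sum_{k=1}^n\tau_k,\qquad\textrm{where }\ \tau_k=32\,k^2(2k+1)^2\,w(n)^2\,\lceil\log(2k+1)\rceil .
\]
In particular, $\rho(n)=O(n^5w(n)^2\log n)$, and by~\eqref{eq:flat}, $\rho(n)=O(n^7\log^7n)$.
\end{theorem}

\begin{proof}
First let $P$ be a polytope. Put $t_{n+1}=0$ and $t_k=t_{k+1}+\tau_k$ for $k=n,\ldots,1$. Consider the following statements, the first for $0\le k\le n$ and the second for $1\le k\le n$.
\begin{enumerate}
\item[$(\mathrm A_k)$] For every frame of order $k$ for $P$, the set $\{x\in P^{(t_{k+1})}:\varphi(x)\le(2k+1)w\}$ is infeasible in the system of the frame.
\item[$(\mathrm B_k)$] For every frame of order $k$ for $P$, we have $\varphi>2kw$ on $P^{(t_k)}$.
\end{enumerate}
Statement $(\mathrm A_n)$ holds because the system of a frame of order $n$ is $[\Z^n]$.

We show that $(\mathrm A_k)$ implies $(\mathrm B_k)$ for $k\ge1$. Fix a frame of order $k$. Apply Corollary~\ref{cor:transfer} to $Q=P^{(t_{k+1})}$, the objective $\varphi$, and the vectors $\tilde d_1,\ldots,\tilde d_k$ of Lemma~\ref{lem:narrow}, with
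\[
\beta=\gamma=W=(2k+1)w,\qquad i=\lceil\log(2k+1)\rceil .
\]
The first hypothesis holds because $\varphi\ge0$ on $P$, the second is $(\mathrm A_k)$, and the third is Lemma~\ref{lem:narrow}. Since $\gamma/2^i\le w$, we get $\varphi>2kw$ on $Q^{(\tau_k)}=P^{(t_k)}$.

Next we show that $(\mathrm B_{k+1})$ implies $(\mathrm A_k)$ for $k<n$. Suppose that a frame of order $k$ and a point $x^\star\in P^{(t_{k+1})}\cap U(d_1,\ldots,d_k)$ satisfy $\varphi(x^\star)\le(2k+1)w$. Lemma~\ref{lem:extend} gives a frame of order $k+1$ for $P$ with $\varphi^+(x^\star)\le2(k+1)w$. This contradicts $(\mathrm B_{k+1})$.

By downward induction, $(\mathrm A_0)$ holds. For a frame of order $0$ with $\varphi=0$, it says that $P^{(t_1)}=\emptyset$.

If $P$ is a compact convex set, enclose it in a box, and cut off each integer point of the box by a halfspace containing $P$. This gives a polytope without integer points that contains $P$, and the claim follows because the closure preserves inclusions.

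Finally, let $P\neq\emptyset$ be a rational polyhedron with recession cone $R$, and let $L$ be the linear span of $R$. Then $P+L$ has no integer point. Indeed, if $z$ were one, and $g$ is an integer vector in the relative interior of $R$, then $z+sg\in P$ for all large $s\in\N$. After a unimodular change of coordinates, $L$ is the kernel of the projection $\pi$ onto the first $r$ coordinates, where $1\le r\le n$. Then $\pi(P)$ is a polytope in $\R^r$ without integer points. An integer vector in $\R^r$ pulls back to an integer vector in $\R^n$, so $\pi(P^{(s)})\subseteq\pi(P)^{(s)}$ for all $s$. The claim follows because the stated bound is nondecreasing in $n$.
\end{proof}

\begin{remark}
The proof in~\cite{CCT} slices along the same flat directions. The difference is that we never wait for a slice to become a face. Lemma~\ref{lem:extend} places every slice, even an interior one, in a narrow sublevel set, and Theorem~\ref{thm:transfer} removes sublevel sets directly. All slices at one level of~\eqref{eq:chain} are thus treated during the same rounds, which is why the costs $\tau_k$ are added. Any polynomial bound on $w(n)$ gives a polynomial bound on $\rho(n)$; for instance,~\cite{KL} gives $O(n^9\log n)$.
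\end{remark}

\section{Polyhedra with integer points}

We now bound the Chv\'atal rank of polyhedra that need not be empty. The bounds are stated in terms of $\rho=\rho(n)\ge1$, and Theorem~\ref{thm:main} makes them polynomial in $n$.

\subsection{Depth of valid inequalities}

We start with a lemma of Chv\'atal, Cook and Hartmann~\cite{CCH}, and include its short proof. It uses the fact that $F'=Q'\cap F$ for every face $F$ of a rational polyhedron $Q$~\cite[Section 23.1]{sch}.

\begin{lemma}\label{lem:gap}
Let $Q\subseteq\R^n$ be a rational polyhedron, $a\in\Z^n$, $b\in\Z$, and let $g\ge0$ be an integer. Suppose that $\ip{a}{x}\le b$ holds on $Q\cap\Z^n$ and that $h_Q(a)<b+g+1$. Then $\ip{a}{x}\le b$ holds on $Q^{(t)}$ for $t=1+g(\rho+1)$.
\end{lemma}

\begin{proof}
After one round, $\ip{a}{x}\le b+g$ holds. If $g\ge1$, the face on which equality holds has no integer point, so it disappears within $\rho$ further rounds. One more round gives $\ip{a}{x}\le b+g-1$. Repeat this $g$ times in all.
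\end{proof}

Thus an optimal value can be certified in depth polynomial in $n$ and linear in the additive integrality gap. When the reversed set is narrow, the dependence on the gap becomes logarithmic. The rounding of a scaled objective in the next proof follows the idea of~\cite{BEHS,ES}.

\begin{theorem}\label{thm:valid}
Let $Q\subseteq\R^n$ be a rational polyhedron, $c\in\Z^n$ and $\delta\in\Z$. Suppose that $\ip{c}{x}\le\delta$ holds on $Q\cap\Z^n$ and that $h_Q(c)\le\delta+\gamma$, where $\gamma\ge1$. Suppose also that $c$ is in the span of vectors $d_1,\ldots,d_k\in\Z^n$, $k\le n$, along each of which the set $C=\{x\in Q:\ip{c}{x}>\delta\}$ has width at most $W\in\N$. Then $\ip{c}{x}\le\delta$ holds on $Q^{(t)}$ for all $t\ge5nW\rho\,(2+\log\gamma)$.
\end{theorem}

\begin{proof}
We show that, for any $\gamma>0$ with $h_Q(c)\le\delta+\gamma$, the inequality $\ip{c}{x}\le\delta+\gamma/2$ holds after $s=5nW\rho$ rounds. This suffices: $\lfloor\log\gamma\rfloor+1$ repetitions bring the gap below $1$, and one more round closes it.

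Suppose that $x^\star\in Q^{(s)}$ has $\ip{c}{x^\star}>\delta+\gamma/2$. Put $N=nW/\gamma$ and write $Nc=\sum_j\nu_jd_j$. Round each $\nu_j$ to a nearest integer, and let $a\in\Z^n$ be the resulting combination of the $d_j$. For $x$ in the topological closure of $C$,
\begin{equation}\label{eq:round}
\ip{a}{x-x^\star}\le N\ip{c}{x-x^\star}+nW/2 .
\end{equation}
The right hand side is negative when $\ip{c}{x}=\delta$. If $x\in Q\setminus C$, the segment from $x^\star$ to $x$ contains such a point of the closure of $C$, so $\ip{a}{x}<\ip{a}{x^\star}$. In particular, all integer points of $Q$ satisfy $\ip{a}{x}\le b$, where $b=\lceil\ip{a}{x^\star}\rceil-1$.

For $x\in C$, the right hand side of~\eqref{eq:round} is at most $N\gamma/2+nW/2=nW$. Hence $h_Q(a)\le b+1+nW$. By Lemma~\ref{lem:gap} with $g=nW+1$, the inequality $\ip{a}{x}\le b$ holds after $1+(nW+1)(\rho+1)\le s$ rounds. But $x^\star$ violates it.
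\end{proof}

\subsection{Polytopes in a box}

\begin{theorem}\label{thm:box}
Let $W\in\N$. Every rational polytope $P\subseteq[0,W]^n$ has Chv\'atal rank $O\big(n^2W\rho(n)\log(2nW)\big)$.
\end{theorem}

\begin{proof}
If $P$ is empty, its rank is at most $\rho$. Otherwise, by Cramer's rule, $P_I$ is described by inequalities $\ip{c}{x}\le\delta$ with $c\in\Z^n$, $\|c\|_\infty\le(nW)^n$ and $\delta=h_{P_I}(c)$. (The normals can be taken to be vectors of maximal minors of $(n-1)\times n$ matrices whose rows are unit vectors or differences of vertices of $P_I$.) For each of these inequalities, $h_P(c)-\delta\le W\|c\|_1\le(nW)^{n+1}$. Apply Theorem~\ref{thm:valid} with the unit vectors as $d_1,\ldots,d_n$ and $\gamma=(nW)^{n+1}$.
\end{proof}

\subsection{Matrices with bounded subdeterminants}

In this subsection, $\Delta\in\N$, $b\in\Q^m$, and $A\in\Z^{m\times n}$ is a matrix with rows $A_1,\ldots,A_m$, all of whose square submatrices have determinant at most $\Delta$ in absolute value. Let $P=\{x:Ax\le b\}$, and let $P_j$ be the polyhedron obtained by deleting the $j$th inequality. We use two results of Cook, Gerards, Schrijver and Tardos~\cite{CGST} (see~\cite[Theorems 17.2 and 17.4]{sch}). If $P_I\ne\emptyset$, then
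\begin{enumerate}
\item[(i)] whenever $h_{P_I}(c)$ is finite, $h_P(c)\le h_{P_I}(c)+n\Delta\|c\|_1$, and
\item[(ii)] $P_I$ is described by inequalities whose normals are integer vectors with entries at most $n^{2n}\Delta^n$ in absolute value.
\end{enumerate}

The polyhedron $P$ may be arbitrarily large. The next lemma shows that each constraint affects the integer hull only near its own hyperplane. It rests on the sign-compatible decompositions of~\cite{graver,CGST}.

\begin{lemma}\label{lem:drop}
If $x\in(P_j)_I$ and $\ip{A_j}{x}\le b_j-n\Delta$, then $x\in P_I$.
\end{lemma}

\begin{proof}
The point $x$ is a convex combination of finitely many integer points of $P_j$. Fix a box containing them, and let $Z$ be the finite set of all integer points of $P_j$ in this box. Among the convex combinations $x=\sum_{z\in Z}\lambda_zz$, choose one that minimizes $\sum_z\lambda_z\ip{A_j}{z}^2$. We claim that $\ip{A_j}{z-z'}\le n\Delta$ whenever $\lambda_z,\lambda_{z'}>0$. The claim gives $\ip{A_j}{z}\le\ip{A_j}{x}+n\Delta\le b_j$ for every $z$ with $\lambda_z>0$, which proves the lemma.

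Suppose that $\ip{A_j}{z-z'}>n\Delta$ with $\lambda_z,\lambda_{z'}>0$. Let $\tilde A$ consist of the rows of $A$ and the unit vectors. Its subdeterminants are also at most $\Delta$ in absolute value. Let $K$ be the cone of all $v$ such that, for every row $\tilde A_i$,
\[
\ip{\tilde A_i}{v}\ge0\ \textrm{ if }\ip{\tilde A_i}{z-z'}\ge0,\qquad \ip{\tilde A_i}{v}\le0\ \textrm{ otherwise.}
\]
This cone is pointed and contains $z-z'$. Each of its extreme rays is generated by the vector $g$ of signed maximal minors of $n-1$ rows of $\tilde A$, up to sign. Then $\ip{A_j}{g}$ is, up to sign, zero or a subdeterminant of $\tilde A$, so $0\le\ip{A_j}{g}\le\Delta$.

By Carath\'eodory's theorem, $z-z'$ is a nonnegative combination of at most $n$ such generators. One of its terms $\mu g$ has $\mu\ip{A_j}{g}>\Delta$, so that $\ip{A_j}{g}>0$ and $\mu>1$. Thus $g$ and $z-z'-g$ both lie in $K$, and both have positive inner product with $A_j$. It follows that $\tilde A(z-g)$ and $\tilde A(z'+g)$ lie between $\tilde Az'$ and $\tilde Az$ in every coordinate, and strictly between them in coordinate $j$. In particular, $z-g$ and $z'+g$ belong to $Z$. Moving equal weight from $z$ and $z'$ to these two points preserves $x$ and strictly decreases the sum of squares, a contradiction.
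\end{proof}

\begin{theorem}\label{thm:matrix}
The Chv\'atal rank of $P=\{x:Ax\le b\}$ is $O\big(m\,n^3\Delta\,\rho(n)\log(2n\Delta)\big)$. Regardless of $m$, it is $O\big(n^5\Delta^3\rho(n)\log(2n\Delta)\big)$.
\end{theorem}

\begin{proof}
Let $\gamma=n^{2n+2}\Delta^{n+1}$ and $\tau=\lceil5n^2\Delta\rho\,(2+\log\gamma)\rceil=O(n^3\Delta\rho\log(2n\Delta))$. We prove by induction on $m$ that the rank is at most $m\tau$. For $m=0$ we have $P=\R^n=P_I$. If $P$ is empty, the rank is at most $\rho\le\tau$. So assume that $m\ge1$ and $P_I\ne\emptyset$, and let $Q=P^{((m-1)\tau)}$.

By the induction hypothesis, $Q\subseteq(P_j)_I$ for every $j$. By Lemma~\ref{lem:drop}, every $x\in Q\setminus P_I$ satisfies $b_j-n\Delta<\ip{A_j}{x}\le b_j$ for all $j$. Hence $Q\setminus P_I$ has width at most $n\Delta$ along every row of $A$.

Take an inequality $\ip{c}{x}\le\delta$ in the description (ii), with $\delta=h_{P_I}(c)$. By (i), $h_Q(c)\le h_P(c)\le\delta+\gamma$. Since $h_P(c)$ is finite, $c$ is in the span of at most $n$ rows of $A$. Moreover, the points of $Q$ that violate the inequality lie in $Q\setminus P_I$. Theorem~\ref{thm:valid}, with $W=n\Delta$, shows that the inequality holds on $Q^{(\tau)}$. Thus $P^{(m\tau)}=P_I$.

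For the second bound, keep only the tightest among inequalities with the same left hand side. Lee, Paat, Stallknecht and Xu~\cite{LPSX} proved that an integer matrix with $n$ columns, rank $n$, and all $n\times n$ subdeterminants at most $\Delta$ in absolute value has $O(n^2\Delta^2)$ distinct rows. Applied to $A$ with the unit vectors appended, this gives $m=O(n^2\Delta^2)$.
\end{proof}

\subsection{Tightness of the bounds}

\begin{example}
For $r\in\N$, the triangle $T_r$ of Example~\ref{ex:triangle} lies in $[0,r]^2$ and has rank at least $2r$. It is described by
\[
-x_1\le0,\qquad x_1-2rx_2\le0,\qquad x_1+2rx_2\le2r,
\]
a system with $m=3$ and $\Delta=4r$. So the dependence on $W$ in Theorem~\ref{thm:box}, and on $\Delta$ in the first bound of Theorem~\ref{thm:matrix}, is optimal up to a logarithmic factor.
\end{example}

\begin{example}
The polytope of all $x\in[0,1]^n$ with
\[
\sum_{i\in J}x_i+\sum_{i\notin J}(1-x_i)\ge\frac12\qquad\textrm{for all }J\subseteq\{1,\ldots,n\}
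\]
has no integer point and has rank $n$~\cite{CCH}. Together with Theorem~\ref{thm:main}, this gives
\[
n\le\rho(n)=O(n^7\log^7n).
\]
\end{example}

\begin{remark}
These bounds show that $\rho(n)$ grows polynomially, but they do not determine its exponent. We do not expect the exponent $7$ to be optimal, and we do not know whether $\rho(n)$ is superlinear.
\end{remark}

\end{document}
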